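\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand\CC{\mathbb{C}}
\newcommand\FF{\mathbb{F}}
\newcommand\PP{\mathbb{P}}
\newcommand\WW{\mathbb{W}}
\newcommand\cA{\mathcal{A}}
\newcommand\cC{\mathcal{C}}
\newcommand\cE{\mathcal{E}}
\newcommand\cG{\mathcal{G}}
\newcommand\cH{\mathcal{H}}
\newcommand\cJ{\mathcal{J}}
\newcommand\cL{\mathcal{L}}
\newcommand\cN{\mathcal{N}}
\newcommand\cO{\mathcal{O}}
\newcommand\cS{\mathcal{S}}
\newcommand\cT{\mathcal{T}}
\newcommand\Db{\mathbf{D}^{\mathrm{b}}}
\newcommand\sHom{\mathcal{H}om}
\newcommand\sEnd{\mathcal{E}nd}
\newcommand\sExt{\mathcal{E}xt}
\DeclareMathOperator\Aut{Aut}
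\DeclareMathOperator\Ext{Ext}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\RHom{RHom}
\DeclareMathOperator\rk{rk}

\title{Classification of terminal orders with exceptional collections of arbitrary length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Belmans and Presotto realised the numerical blowups of $\PP^2$ of rank~4 by maximal orders with a full exceptional collection. We settle the corresponding problem in every rank. A terminal order on a complex projective surface has a full exceptional collection if and only if it is birational to a noncommutative plane. The resulting Euler forms are exactly the iterated numerical blowups of $\PP^2$ and $\PP^1\times\PP^1$ in which all multiplicities different from~1 are equal. In rank~4 the known orders are the only ones of their type, and in each higher rank some numerical blowup is not realised. The main step applies to arbitrary orders: a silting object forces the Brauer class to have Kodaira dimension~$-\infty$.
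\end{abstract}

\tableofcontents

\section{Introduction}
De Thanhoffer de V\"olcsey and Van den Bergh \cite{dTV} studied lattices which behave like the Grothendieck group of a surface, and defined a way to blow them up. Let $\Lambda$ be such a lattice, with Euler form $\langle-,-\rangle$ and rank function $\rk$. Its \emph{numerical blowup of multiplicity $m$} is $\Lambda\oplus\mathbb{Z}e$, where
\[
 \langle e,e\rangle=1,\qquad \langle e,x\rangle=0,\qquad \langle x,e\rangle=m\rk x,\qquad \rk e=0\qquad(x\in\Lambda).
\]
We write $\mathrm{A}(m_1,\dots,m_k)$ and $\mathrm{B}(m_1,\dots,m_k)$ for the iterated numerical blowups of $\mathrm{K}_0(\PP^1\times\PP^1)$ and $\mathrm{K}_0(\PP^2)$. In rank~4 the only lattices of surface type with an exceptional basis are $\mathrm{A}$ and the $\mathrm{B}(m)$ \cite[theorem~A]{dTV}. In higher rank, Perling \cite{Pe} and Kuznetsov \cite{Ku} showed that every geometric pseudolattice with an exceptional basis is one of these iterated blowups.

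An ordinary blowup has multiplicity~1. Type $\mathrm{B}(2)$ was realised by a noncommutative $\PP^1$-bundle in \cite{dTP}. Belmans and Presotto \cite[theorem~1]{BP} then realised every $\mathrm{B}(m)$ with $m\geq2$, by pulling back a maximal order of degree $m$ on $\PP^2$ to the blowup of an unramified point. The two constructions are compared in \cite{BPV}. It is natural to ask whether these are all the orders of type $\mathrm{B}(m)$, and whether every iterated numerical blowup comes from an order.

We answer both questions for terminal orders, which are the smooth objects in the minimal model program of Chan and Ingalls \cite{CI}. We work over~$\CC$. By a \emph{noncommutative plane} we mean a terminal order on $\PP^2$ which is unramified or ramified on a cubic.

\begin{theorem}\label{thm:main}
For a terminal order $\cA$ on a smooth projective surface $X$, with Brauer class $\alpha\in\operatorname{Br}\CC(X)$, the following are equivalent:
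\begin{enumerate}
\item $\Db(\cA)$ has a full exceptional collection;
\item $\Db(\cA)$ has a silting object;
\item a birational map $X\dashrightarrow\PP^2$ identifies $\alpha$ with the class of a noncommutative plane.
\end{enumerate}
Up to isometry, the Euler forms of these orders are precisely the $\mathrm{A}(m_1,\dots,m_k)$ and $\mathrm{B}(m_1,\dots,m_k)$ for which there is an $m\geq1$ with $m_1,\dots,m_k\in\{1,m\}$.
\end{theorem}

The collection may have any length, need not be strong, and may consist of arbitrary complexes.

\begin{corollary}\label{cor:main}
\begin{enumerate}
\item A terminal order with a full exceptional collection of type $\mathrm{B}(m)$, $m\geq2$, is Morita equivalent to one of the orders of \cite{BP}.
\item No terminal order has a full exceptional collection of type $\mathrm{B}(2,3,1,\dots,1)$. This gives an unrealised Euler form in every rank $\geq5$.
\end{enumerate}
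\end{corollary}

The collections are constructed in section~\ref{sec:construction}. This part adapts known methods: Van den Bergh's blowup \cite{VdB}, which Rains \cite{Ra} identified with a blowup of orders, and noncommutative elementary transformations, see \cite{PV,Ra}. The difficult direction is the converse. It rests on the following result, which needs no regularity or maximality.

\begin{theorem}\label{thm:kodaira}
Let $\cA$ be any order on an integral projective surface. If $\Db(\cA)$ has a silting object, then the Brauer class of $\cA$ has Kodaira dimension~$-\infty$.
\end{theorem}

The closest earlier results concern the case $\cA=\cO_X$, where the implication from (1) to (3) is Orlov's rationality conjecture for surfaces. Lin and Zhang proved it for collections of line bundles \cite{LZ1}, and in further cases including collections with at most three blocks \cite{LZ2}. They use Hochschild cohomology. Our proof, given in section~\ref{sec:silting}, starts from truncations of skyscraper sheaves, an idea also used in \cite{KO,Pi}. From these we extract a family of quiver representations, and we modify it until one of its stable factors moves. The determinantal curves of that factor then have negative canonical degree. In section~\ref{sec:classification} we deduce theorem~\ref{thm:main}.

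\section{Preliminaries}

\subsection{Terminal orders}
An order on a surface $X$ is a coherent torsion-free $\cO_X$-algebra $\cA$ whose generic fibre is central simple over $\CC(X)$. We use right modules, and normalise the rank by $\rk\cA=1$.

On a smooth projective model $X$, the Brauer class $\alpha$ has a ramification curve $D=\sum D_i$. The normalisation of $D_i$ carries a connected cyclic cover $\tilde D_i$ of degree $e_i\geq2$, with a distinguished generator of its Galois group. Put
\[
 \Delta_X=\sum(1-1/e_i)D_i.
\]
We say that $\alpha$ has \emph{Kodaira dimension $-\infty$} if $(K_X+\Delta_X)\cdot C<0$ for some nef divisor $C$ on some smooth projective model. This persists on higher models, by pulling back $C$.

A maximal order on $X$ is \emph{terminal} if $D$ has only nodes, and at each node the two covers ramify with the same index, one of them totally. The covers are unramified elsewhere \cite{AM}. We use the following facts from \cite{CI}, with Serre duality taken from \cite{VV}.
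\begin{description}
\item[(T1)] Every $\alpha$ becomes terminal after blowing up points of the ramification curve. A blowup $\pi\colon Y\to X$ of a terminal model is terminal, and $K_Y+\Delta_Y-\pi^*(K_X+\Delta_X)$ is effective.
\item[(T2)] Every terminal model is an iterated blowup of a terminal model which has $K+\Delta$ nef, or is $\PP^2$, or is a $\PP^1$-bundle with $K+\Delta$ negative on the fibres.
\item[(T3)] A terminal order has global dimension~2. Hence reflexive modules are locally projective, and terminal orders with the same $(X,\alpha)$ are Morita equivalent.
\item[(T4)] There are invertible ideals $\cJ_i$ with $\cJ_i^{e_i}=\cA(-D_i)$. Away from the nodes, $\cA/\cJ_i$ is Azumaya over $\tilde D_i$, and conjugation by $\cJ_i$ induces the distinguished generator. The Serre functor is $-\otimes\omega_\cA[2]$, where $\omega_\cA=\omega_X\otimes\prod\cJ_i^{1-e_i}$.
\end{description}
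Since $\tilde D_i$ is connected, a locally projective module $\cL$ is \emph{balanced}: at a smooth point of $D$ all simple modules occur equally often in its top. In particular its completion there depends only on its rank.

\begin{lemma}\label{lem:RR}
Let $\cA$ be terminal and $\cL$ locally projective. Let $\cN$ be a module whose cycle as an $\cO_X$-module is a curve $C$, meeting $D$ in finitely many points, all smooth on $D$. Then
\[
 \chi(\cL,\cN\otimes\omega_\cA)-\chi(\cL,\cN)=\rk\cL\,(K_X+\Delta_X)\cdot C.
\]
\end{lemma}
\begin{proof}
Replacing $\cL$ by $\cL(-H)$ adds $\rk\cL\,(H\cdot C)$ to $\chi(\cL,\cN)$. Replacing it by $\cL\cJ_i$ adds $-\chi(\cL/\cL\cJ_i,\cN)$. This depends only on the completions of $\cL$ along $C\cap D_i$, hence only on $\rk\cL$. As $\cJ_i^{e_i}=\cA(-D_i)$, it equals $\rk\cL\,(D_i\cdot C)/e_i$. Now use (T4).
\end{proof}

\subsection{Silting objects}\label{sub:silting}
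An object $T\in\Db(\cA)$ is \emph{silting} if $\Hom(T,T[i])=0$ for $i>0$ and $T$ generates $\Db(\cA)$ as a thick subcategory. A sum of suitable shifts of the members of a full exceptional collection is silting.

Let $\cT_{\geq n}$ (resp.\ $\cT_{\leq n}$) be the closure under extensions and summands of the $T[-i]$ with $i\geq n$ (resp.\ $i\leq n$). Then $\Hom(\cT_{\geq n},\cT_{\leq n-1})=0$. By \cite[\S2]{AI}, every object $P$ has a tower of triangles
\begin{equation}\label{eq:tower}
 T_n\to P^n\to P^{n-1},\qquad T_n\in\operatorname{add}T[-n],
\end{equation}
with $P^n=0$ for $n\gg0$ and $P^n=P$ for $n\ll0$. Thus $P^n\in\cT_{\geq n}$, and the fibre of $P^n\to P$ lies in $\cT_{\leq n}$. It also follows that $\mathrm{K}_0(\cA)$ is finitely generated.

\subsection{Quiver representations}
Our quivers have sources $1,\dots,r$, one sink $0$, and a finite-dimensional space $W_i$ of arrows from $i$ to $0$. A representation $N$ consists of maps $W_i\otimes N_i\to N_0$. A \emph{presentation} is a map of finite-dimensional vector spaces $f\colon V\to\bigoplus_{i\geq1}W_i\otimes F_i$, regarded as a two-term complex of projective representations. It induces
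\[
 N(f)\colon\bigoplus_{i\geq1}\Hom(F_i,N_i)\to\Hom(V,N_0),
\]
with kernel $\Hom(f,N)$ and cokernel $\Ext^1(f,N)$. The space $\Ext^1(f',f)$ consists of the maps $\delta\colon V'\to\bigoplus W_i\otimes F_i$ modulo homotopy. We identify a representation $F$ generated at the sources with its projective resolution, for which $V=\ker(\bigoplus W_i\otimes F_i\to F_0)$.

Positive rational \emph{weights} $a_i$ define the slope $\sum a_i\dim N_i/\dim N_0\in[0,\infty]$. By the slopes of $N$ we mean those of its Harder--Narasimhan factors, and $N^{>\mu}\subseteq N^{\geq\mu}$ denote steps of that filtration.

Fix a rational $\mu>0$. For a sufficiently divisible integer $t$, let $\WW$ be the space of presentations with $\dim V=t\mu$ and $\dim F_i=ta_i$. If $N(f)$ is bijective for some $f\in\WW$, then $N$ is zero or semistable of slope $\mu$. Conversely, the semistable representations of slope $\mu$ and fixed dimension have a projective moduli space \cite{Ki}. The functions $\det N(f)$ span the semi-invariants of their weight \cite{DW,SV}. So for sufficiently divisible $t$ they are sections of an ample line bundle on this space, without common zeros.

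\begin{lemma}\label{lem:rank}
Suppose that all slopes of $N$ are $<\mu$ (resp.\ $>\mu$), and that $t$ is sufficiently divisible in terms of $\dim N$. Then $N(f)$ is injective (resp.\ surjective) outside a subset of codimension $\geq2$ in $\WW$.
\end{lemma}
\begin{proof}
We may assume that $N$ is semistable, of slope $\nu\neq0,\infty$. If $\nu<\mu$, choose $V'\subsetneq V$ of dimension $t\nu$. Then $\det N(f|_{V'})$ is a nonzero maximal minor of $N(f)$. The equation of a divisorial component of the bad locus divides it, so it depends only on $f|_{V'}$. It is also $\mathrm{GL}(V)$-semi-invariant, hence constant, which is absurd. If $\nu>\mu$, argue in the same way with quotients of the $F_i$ of dimension $ta_i\mu/\nu$.
\end{proof}

\subsection{Families of representations}
Let $\cA$ be Azumaya on a smooth irreducible affine surface $U$, and let $P_y$ be the simple module at $y\in U$. A \emph{family} $B$ consists of projective modules $\cL_0^B,\dots,\cL_r^B$ and maps $W_i\otimes\cL_0^B\to\cL_i^B$. Its members are the representations $B_y=\Hom(\cL_\bullet^B,P_y)$, so subfamilies correspond to quotient modules. The family is \emph{constant} if its members over a dense open set are isomorphic.

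\'Etale locally, $B$ is an ordinary family of representations. Forgetting the action of $\cA$ replaces each $B_y$ by a fixed multiple. Canonical subobjects of the geometric generic member, such as Harder--Narasimhan steps, descend to subfamilies after shrinking $U$. We always shrink $U$ so that the generic properties in use hold for all members.

For a presentation $f$, let $\cC_f^B$ be the complex $V\otimes\cL_0^B\to\bigoplus F_i\otimes\cL_i^B$ in degrees $-1,0$, and let $\cN_f^B$ be its cokernel. Then $\Hom(\cN_f^B,P_y)=\Hom(f,B_y)$.

The next two lemmas pass from nonconstancy to torsion and back. The first uses the idea of Belitskii's reduction of matrix problems \cite{Be}.

\begin{lemma}\label{lem:torsion}
Let $B$ be a nonconstant family, generated at the sources. For general $z\in U$ the sheaf $\cN^B_{B_z}$ has nonzero torsion at $z$.
\end{lemma}
\begin{proof}
We may forget $\cA$ and replace $U$ by irreducible \'etale $U$-schemes. In a frame, $B_y$ is a tuple of matrices $\xi_y$. The space of such tuples is a bimodule over $\prod_i\operatorname{Mat}_{\dim B_i}(\CC)$, and $\Hom(B_z,B_y)=\{\phi\mid\phi\xi_z=\xi_y\phi\}$. Choose $U$, a frame, a subalgebra $\mathfrak{k}$ and a $\mathfrak{k}$-subbimodule $\mathfrak{m}$ such that
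\[
 \xi_y-\xi_z\in\mathfrak{m},\qquad[\mathfrak{k},\xi_y]\subseteq\mathfrak{m},\qquad\Hom(B_z,B_y)\subseteq\mathfrak{k}\qquad\text{for all }y,z,
\]
with $\dim\mathfrak{m}$ minimal. Then $\mathfrak{m}\neq0$. Let $\mathfrak{m}'$ be a maximal subbimodule of $\mathfrak{m}$, and fix one member $\xi$. The group $\mathfrak{k}^\times$ acts by conjugation on $(\xi+\mathfrak{m})/\mathfrak{m}'$.

The general $\xi_y$ do not lie in one orbit. Otherwise a change of frame makes them all congruent to some $\xi'$ modulo $\mathfrak{m}'$, and then $\mathfrak{m}'$ together with $\{\phi\in\mathfrak{k}\mid[\phi,\xi']\in\mathfrak{m}'\}$ contradicts minimality.

The derivation $[-,\xi]\colon\mathfrak{k}\to\mathfrak{m}/\mathfrak{m}'$ restricts to a bimodule map on $\operatorname{rad}\mathfrak{k}$. This restriction vanishes, since otherwise $1+\operatorname{rad}\mathfrak{k}$ would act transitively. So the derivation factors through a semisimple algebra, and equals $[-,\lambda]$ for some $\lambda\in\mathfrak{m}/\mathfrak{m}'$. In the coordinate $\lambda_y=\lambda+\xi_y-\xi$ the action is linear, and every $\phi\in\Hom(B_z,B_y)$ satisfies $\phi\lambda_z=\lambda_y\phi$.

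Now $\mathfrak{m}/\mathfrak{m}'=\Hom_\CC(I',I)$ for simple $\mathfrak{k}$-modules $I,I'$. There are infinitely many orbits, so $I=I'$, and the characteristic polynomial of $\lambda_y$ is nonconstant. For general $z$, some eigenvalue of $\lambda_z$ is therefore not an eigenvalue of the general $\lambda_y$. Let $p$ be the projector onto its generalised eigenspace. The linear form $\phi\mapsto\operatorname{tr}_I(\phi p)$ vanishes on $\Hom(B_z,B_y)$ for general $y$, but not on the identity of $B_z$. It defines a torsion section of $\cN^B_{B_z}$ which is nonzero at $z$.
\end{proof}

\begin{lemma}\label{lem:nonconstant}
Let $\cL$ be a projective module. Suppose that for each $z$ in a dense subset of $U$ we have a map of coherent modules $W_z\otimes\cL\to\cG_z$, such that $\cG_z$ is torsion-free at $z$ and the cokernel has a nonzero section supported at $z$. Then for some $z_1,\dots,z_n$ these maps define a nonconstant family on a smaller open set.
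\end{lemma}
\begin{proof}
Suppose not. A constant family is generically \'etale locally trivial. So for any finitely many $z$ there is a rational connection on the $\cO_U$-module $\cL$ which generically preserves the kernels of the maps $W_z\otimes\cL\to\cG_z$. Rational connections form a finite-dimensional affine space over $\CC(U)$, and these conditions are affine linear. Hence one connection preserves all the kernels.

Choose a $z$ at which it is regular. Near $z$ the kernel is saturated, so the image $\mathcal{I}\subseteq\cG_z$ inherits a regular connection and is locally free. Then $\mathrm{H}^0_z(\cG_z/\mathcal{I})\subseteq\mathrm{H}^1_z(\mathcal{I})=0$, a contradiction.
\end{proof}

\section{Construction}\label{sec:construction}
In this section $m\geq2$; the case $m=1$ is covered by \cite{Or}. Call a terminal order \emph{standard} if it has rank $m^2$ over $\cO_X$, if $D\neq0$, and if all $e_i=m$. Its generic fibre is then a division algebra. We put $\cJ=\prod\cJ_i$.

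Call a terminal order on a rational surface \emph{anticanonical} if $D\in|-K_X|$. Then $D$ is a smooth curve of genus one or a cycle of rational curves. In the second case each cover has two branch points, so it is totally ramified at both, and all $e_i$ equal one number $m$.

\subsection{Noncommutative planes}\label{sub:planes}
We recall the relation with Artin--Schelter regular algebras, see \cite{ATV,Ar,VG} and \cite[\S3.1]{BP}. Let $\tilde D$ be a plane cubic with at most nodes, and $\sigma$ a translation of $\tilde D$ such that $\sigma^3$ has order $m$. The associated quadratic regular algebra gives a maximal order $\cS$ of rank $m^2$ on $\PP^2$. It is ramified on a cubic isomorphic to $\tilde D/\langle\sigma^3\rangle$, with cover $\tilde D$ and generator $\sigma^{\pm3}$. The shifts of the algebra give locally projective modules $\cS_i$ of rank one, with $\cS_{-3}\cong\cJ$ and surjections $\cS_i^{\oplus3}\to\cS_{i+1}$. The collection $(\cS_0,\cS_1,\cS_2)$ is full, strong and exceptional, with the Gram matrix of $\PP^2$.

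Every ramified noncommutative plane is Morita equivalent to such an $\cS$. Indeed, by the Artin--Mumford sequence \cite{AM} its covers and their generators glue to a cubic $\tilde D$ with a translation of order $m$, and these data determine $\alpha$. We take for $\sigma$ a cube root of this translation or of its inverse. The choice of embedding of $D$ does not matter, as embeddings of the same multidegree differ by a translation, which lifts to $\tilde D$.

\subsection{Blowups}
\begin{proposition}\label{prop:blowup}
Let $\cA$ be standard, and let $\pi\colon X'\to X$ be the blowup of a point $x$, with exceptional curve $E$. There are a standard order $\cA'\supseteq\pi^*\cA$ and an exceptional $\cA'$-module $\cE$ supported on $E$ such that
\[
 \Db(\cA')=\langle\cE,\Db(\cA)\rangle=\langle\Db(\cA),\cE^+\rangle,\qquad\cE^+=\cE\otimes\omega_{\cA'}^{-1},
\]
where $\Db(\cA)$ is embedded by derived pullback. The object $\mathbf{R}\pi_*\cE^+$ is a simple module which generates $\cE^+$. The Euler form of $\cA'$ is the numerical blowup of that of $\cA$, of multiplicity $m$ if $x\notin D$ and of multiplicity~$1$ if $x\in D$.
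\end{proposition}
\begin{proof}
For $x\notin D$ this is \cite[\S3.3]{BP}, with $\cA'=\pi^*\cA$. For $x\in D$ it is a case of Van den Bergh's blowup formula \cite{VdB}. We give the explicit form that we need, working over the completion at $x$ with the normal forms of \cite{CI}.

If $x$ is a smooth point of $D$, then $\cA$ consists of the $m\times m$ matrices whose entries below the diagonal vanish on $D$. Define $\cA'$ in the same way from the strict transform $D'$. Its modules are cyclic chains
\begin{equation}\label{eq:chain}
 M_1\to\dots\to M_m\to M_1(D')
\end{equation}
whose $m$-fold composites are given by the equation of $D'$. Tensoring with $\cJ^{\pm1}$ shifts the chain. Let $\cE$ be the chain with all $M_i=\cO_E(-1)$ and identity maps between them.

If $x$ is a node, then $\cA=\CC\langle\!\langle u,v\rangle\!\rangle/(vu-\zeta uv)$ for a primitive $m$th root of unity $\zeta$. Put
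\[
 \cA'=\bigoplus_{0\leq i,j<m}\cO_{X'}\bigl(\lfloor(i+j)/m\rfloor E\bigr)u^iv^j.
\]
The ideal $\cJ_E=(u,v)\cA'$ is invertible, and $\cA'/\cJ_E=\cO_{\tilde E}$, where $\tilde E=\PP^1$ has coordinate $u^{-1}v$. Let $\cE=\cO_{\tilde E}(-1)$.

In both cases $\cA'/\pi^*\cA$ is a sum of copies of $\cO_E(-1)$. So $\mathbf{R}\pi_*\cA'=\cA$, and pullback is fully faithful. By \cite{Or}, the cohomology sheaves of an object killed by $\mathbf{R}\pi_*$ are, as $\cO_{X'}$-modules, sums of copies of $\cO_E(-1)$. In the first case the maps $M_i\to M_{i+1}$ of such a module are constant and generically invertible, so it is a sum of copies of $\cE$. In the second case $u$ and $v$ act by constant matrices, so its $\cJ_E$-adic factors are acyclic sheaves on $\tilde E$, again sums of copies of $\cE$. The sheaves $\sHom(\cE,\cE)$ and $\sExt^1(\cE,\cE)$ are $\cO$ and $\cO(-1)$ on $E$, resp.\ $\tilde E$, and the higher ones vanish. So $\cE$ is exceptional, and we obtain the decompositions.

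Near $E$ we have $\omega_{\cA'}\cong\cJ$. Hence $\cE^+$ is the chain $(\cO_E(-1),\dots,\cO_E(-1),\cO_E)$, resp.\ the sheaf $\cO_{\tilde E}$. It is generated by its one-dimensional direct image $S$. Finally $\chi(\cL,S)=\rk\cL$ for locally projective $\cL$, because $\cL$ is balanced at a smooth point of $D$ and free at a node.
\end{proof}

\subsection{Hirzebruch surfaces}
\begin{proposition}\label{prop:hirzebruch}
An anticanonical order on $\FF_n$ is birational to a noncommutative plane. It has a full exceptional collection with the same Gram matrix and ranks as a full exceptional collection on $\FF_n$.
\end{proposition}
\begin{proof}
If $n\neq1$, perform an elementary transformation at a point of $D$ on a general fibre, off the negative section if there is one. This brings $n$ closer to $1$ and preserves the hypothesis. Its inverse is again centred at a point of $D$ on a fibre transverse to $D$. On $\FF_1$ the $(-1)$-curve has intersection number~1 with $D$, so it contracts to a smooth point or a node of a cubic. This proves the first claim. By (T3) we may take all orders to be standard, and we now retrace these steps.

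By a line bundle we mean a locally projective module of rank one. A nonzero map of line bundles is injective. Its cokernel is pure, and its lengths along curves are given by the divisor of the reduced norm. We show by induction that there is a full exceptional collection $(G_1,G_2,\cL_0,\cL_1)$ in which $\cL_0,\cL_1$ are line bundles, $\RHom(\cL_0,\cL_1)=\CC^2$, and the norm divisors of the nonzero maps are fibres.

In this situation $\cL_0^{\oplus2}\to\cL_1$ is surjective. Otherwise all norms vanish on the same fibre. For a basis $\phi_0,\phi_1$, the element $\phi_0^{-1}\phi_1$ of a division algebra then has constant characteristic polynomial, so it is a scalar, which is absurd.

We suppress pullbacks from the notation. On $\PP^2$ the norm divisors of maps $\cS_i\to\cS_{i+1}$ are lines, because three consecutive degrees are positive and add up to $\deg D$. On $\FF_1$ we start from $(\cS_0,\cS_1,\cS_2,\cE^+)$. We take $\cL_0=\cS_1$ and $\cL_1=\ker(\cS_2\to\cE^+)$, and mutate $\cS_2$ to the front.

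For the induction step, blow up a point of $D$ on a transverse fibre, which becomes $E+E'$. Mutating $\cE^+$ through $\cL_1$ gives $\cL_1'=\ker(\cL_1\to\cE^+)$, up to shift. By the surjectivity above, $\RHom(\cL_0,\cL_1')=\CC$. A second mutation gives $\cL_1'/\cL_0$, which is pure, supported on $E'$, and of length one there. In the description \eqref{eq:chain} for the contraction of $E'$, it is a chain of line bundles of degrees $d_1\leq\dots\leq d_m\leq d_1+1$. After twisting the collection by a power of $\omega$, it is therefore the module $\cE$ of that contraction.

Move it to the front, mutating $G_1$ and $G_2$. By proposition~\ref{prop:blowup} the other four objects descend to a full exceptional collection on the new surface. The objects $\cL_i$ descend to line bundles by adjunction, since each simple module at the image of $E'$ is the direct image of a simple module. This completes the induction. The same mutations can be performed for $m=1$, and give the same Gram matrix and ranks.
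\end{proof}

\section{Orders with a silting object}\label{sec:silting}
We now prove theorem~\ref{thm:kodaira}. Let $\cA$ be an order on an integral projective surface $X$, with Brauer class $\alpha$ and silting object $T$. Let $U$ be a dense affine open subset of the smooth Azumaya locus, to be shrunk as needed.

A class in $\Ext^1(G',G)$ is \emph{supported on} a finite set if it vanishes on the complement. It is then killed by every morphism $G\to P_w$ with $w$ outside that set.

\subsection{Pencils}
At any moment, all fixed data are defined over a countable algebraically closed field $k_0\subset\CC$. The group $\Gamma=\Aut(\CC/k_0)$ acts on points, curves and objects. An irreducible curve is \emph{moving} if it is not defined over $k_0$. A point is \emph{generic} if all curves through it are moving. The generic points form one dense $\Gamma$-orbit. A \emph{generic member of a pencil} is an irreducible geometric generic fibre of a rational map from $X$ to a curve, defined over $k_0$.

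\begin{proposition}\label{prop:pencil}
Let $G\in\Db(\cA)$ be such that $\cH^0(G)$ has torsion along a moving curve $C$, and let $\Sigma\subset X$ be finite. For $\gamma\in\Gamma$ consider the condition
\begin{quote}
$(*_\gamma)$ every class in $\Ext^1(\gamma G,G)$ supported at a point of $U\setminus\Sigma$ is zero.
\end{quote}
Then $\alpha$ has Kodaira dimension $-\infty$ in each of the following cases:
\begin{enumerate}
\item[(a)] $(*_\gamma)$ holds for all $\gamma$;
\item[(b)] $C$ is a generic member of a pencil, and $(*_\gamma)$ holds whenever $\gamma C=C$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\cN\subseteq\cH^0(G)$ be the largest submodule supported on $C$, and let $K\supsetneq k_0$ be the field of definition of $C$. The order is hereditary at the generic point of $C$. So there is a cofinite set $C^\circ\subseteq(C\cap U)\setminus\Sigma$ of smooth points near which $\cN$ has projective dimension one and is a direct summand of $G$.

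\emph{Reduction of (a) to (b).} Suppose that $y\in C^\circ\cap\gamma C^\circ$ and $\gamma C\neq C$. Near $y$ the complex $\mathbf{R}\sHom(\gamma\cN,\cN)$ is a nonzero sheaf of finite length in degree one, and a summand of $\mathbf{R}\sHom(\gamma G,G)$. This gives a class supported at $y$ with nonzero germ, contradicting $(*_\gamma)$.

Fix a generic point $y\in C^\circ$. We have shown that $\gamma y\in C^\circ$ implies $\gamma C=C$. Hence $K\subseteq k_0(y)$, and $y$ has an infinite orbit under $\Aut(\CC/K)$. So the function field of $C$ over $K$ is $k_0(y)$, which is the function field of $X$ over $k_0$. The inclusion $K\subset k_0(y)$ defines a pencil with generic member $C$.

\emph{A vanishing result.} Resolve the pencil on a smooth model $Y\to X$ over $k_0$, and choose a maximal order $\cA_Y$ containing the image of $\cA$. The normalisation $\tilde C$ of $C$ is a fibre on $Y$. The order $\cA_Y|_{\tilde C}$ is hereditary. It has $e_i$ simple modules at each point of $\tilde C\cap D_i$, and the group $\Aut(\CC/K)$ permutes all simple modules over $\tilde C\cap D_i$ transitively, because $\tilde D_i$ is irreducible.

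Let $\cN_1$ be the last of the modules $\mathcal{I}_C^k\cN$ which is nonzero at the generic point of $C$. Let $\bar\cN$ be its base change to $\cA_Y|_{\tilde C}$, modulo torsion. This is functorial in $G$. The map $\sEnd\,\cN\to\sEnd\,\bar\cN$ is generically surjective, by the structure of modules over a discrete valuation ring. After replacing $G$ by a finite sum of conjugates under $\Aut(\CC/K)$ and enlarging $\Sigma$, we may assume that $\bar\cN$ is balanced.

Take a general $y\in C$ and a small affine neighbourhood $O$ of $y$ in $X$. An endomorphism of $\bar\cN$ over $(C\cap O)\setminus y$ lifts to an endomorphism $h$ of $G$ over $O\setminus y$. The Mayer--Vietoris boundary of $h$ in $\Ext^1(G,G)$ is supported at $y$, so it vanishes. Thus $h$ is a difference of endomorphisms of $G$ defined on $X\setminus y$ and on $O$. These induce endomorphisms of $\bar\cN$ on the affine cover $\{\tilde C\setminus y,\,C\cap O\}$. We conclude that $\mathrm{H}^1(\tilde C,\sEnd\,\bar\cN)=0$.

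\emph{Conclusion.} By Tsen's theorem, $\sEnd\,\bar\cN$ is an order in the endomorphism algebra of a vector bundle, say of rank $\rho$. At a point of $\tilde C\cap D_i$ it is hereditary with $e_i$ equal blocks, so it has colength $\frac12\rho^2(1-1/e_i)$. Therefore
\[
 0<\chi(\sEnd\,\bar\cN)=\rho^2\bigl(1-g(\tilde C)-\tfrac12\Delta_Y\cdot\tilde C\bigr)=-\tfrac12\rho^2(K_Y+\Delta_Y)\cdot\tilde C.\qedhere
\]
\end{proof}

For the rest of this section we assume, for a contradiction, that $\alpha$ does not have Kodaira dimension $-\infty$.

\subsection{Linear systems}
Suppose we are given a quiver as before, objects $G_0,\dots,G_r\in\Db(\cA)$, and linear maps $W_i\to\Hom(G_0,G_i)$. Shrink $U$ so that all cohomology modules of the $G_i$ are projective on it. The $\cH^0(G_i)$ form a family $R$, with $R_y=\Hom(G_\bullet,P_y)$.

A presentation $f$ has a cone $\tilde f=\operatorname{Cone}(V\otimes G_0\to\bigoplus F_i\otimes G_i)$. A class $\delta\in\Ext^1(f',f)$ gives
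\[
 \tilde\delta\colon\tilde f'\to V'\otimes G_0[1]\to\bigoplus F_i\otimes G_i[1]\to\tilde f[1].
\]
Over $U$ the $G_i$ and the maps between them split according to cohomological degree. So $\cC_f^R$ is a direct summand of $\tilde f|_U$, compatibly with the classes $\tilde\delta$.

Every $\phi\in\Hom(f,R_w)$ extends to $\tilde f\to P_w$, and $\Ext^1(f',R_w)$ embeds in $\Ext^1(\tilde f',P_w)$. This gives the following.

\begin{lemma}\label{lem:killed}
Let $\tilde\delta$ be supported on a finite set not containing $w\in U$. Let $N\subseteq R_w$ satisfy $\Hom(f',R_w/N)=0$. Then $\phi\delta=0$ in $\Ext^1(f',N)$ for every $\phi\in\Hom(f,N)$.\qed
\end{lemma}

\begin{definition}\label{def:system}
The data above, together with a finite set $\Sigma\subset X$ and a representation $Q$, form a \emph{linear system} if the following holds. For all presentations $f,f'$ with $\Hom(f',Q)=0$, every class in $\Ext^1(\tilde f',\tilde f)$ supported on a finite subset of $X\setminus\Sigma$ is of the form $\tilde\delta$.

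A linear system equipped with weights and a rational number $\mu>0$ is \emph{active} if
\begin{enumerate}
\item all slopes of $Q$ are $<\mu$;
\item $Z=R^{\geq\mu}$ is nonconstant;
\item $A=R^{>\mu}$ is constant.
\end{enumerate}
We then put $M=Z/A$. The \emph{size} of the system is the pair of dimensions $(\dim Z_0,\dim M_0)$ at the sink, ordered lexicographically.
\end{definition}

If the first two conditions hold, the third can be achieved by increasing $\mu$, because a family of slope $\infty$ is semisimple and so constant. We always take $U$ disjoint from $\Sigma$.

\begin{proposition}
There exists an active linear system.
\end{proposition}
\begin{proof}
Choose a tower \eqref{eq:tower} for $P_z$ at one generic point, and transport it to the other generic points by $\Gamma$. A class $\gamma P_z^n\to P_z^n[1]$ supported away from $z$ is killed by $P_z^n\to P_z$. It therefore factors through $\cT_{\leq n-1}$ and vanishes. By proposition~\ref{prop:pencil}(a), no $\cH^0(P_z^n)$ has torsion along a curve through $z$.

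Choose $n$ such that $\cH^0(P_z^n)$ is torsion-free at $z$ but $\cH^0(P_z^{n-1})$ is not. Put $G_0=T[-n]$, and let $W_z$ be the kernel of $\Hom(G_0,P_z^n)\to\Hom(G_0,P_z)$. Since $\Hom(G_0,P_z^{n-1})$ embeds in $\Hom(G_0,P_z)$, the space $W_z$ consists of the maps factoring through $T_n$. So the cokernel of $W_z\otimes\cH^0(G_0)\to\cH^0(P_z^n)$ is the kernel of $\cH^0(P_z^{n-1})\to\cH^1(T_n)$. As $\cH^1(T_n)$ is locally free at $z$, this cokernel has a nonzero section supported at $z$.

By lemma~\ref{lem:nonconstant} there are $z_1,\dots,z_r$ such that $G_i=P^n_{z_i}$ and $W_i=W_{z_i}$ define a nonconstant family $R$. We claim that this is a linear system with $\Sigma=\{z_1,\dots,z_r\}$ and $Q=0$.

Let $\Omega\in\cT_{\leq n}$ be the fibre of $\bigoplus F_i\otimes G_i\to\bigoplus F_i\otimes P_{z_i}$. The presentation $f$ lifts to $V\otimes G_0\to\Omega$. The cone $H$ of this lift lies in $\cT_{\leq n}$ and fits in a triangle $H\to\tilde f\to\bigoplus F_i\otimes P_{z_i}$. A class supported away from $\Sigma$ lifts to $\tilde f'\to H[1]$. It vanishes on $\bigoplus F_i'\otimes G_i\in\cT_{\geq n}$, so it comes from a map $V'\otimes G_0\to H$. This map lifts to $\Omega$ because $\Hom(G_0,G_0[1])=0$. The resulting map to $\bigoplus F_i\otimes G_i$ has entries in the $W_i$, which proves the claim.

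Take all weights equal to~1. The factor of slope $0$ is constant and splits off, so $R^{>0}$ is nonconstant. Hence a suitable $\mu$ makes the system active.
\end{proof}

We next enlarge an active system by imposing conditions at points $z_1,\dots,z_n\in U$. Let $\zeta_j\colon V_j\hookrightarrow\bigoplus_iW_i\otimes Z_{z_j,i}$ be the presentation of $Z_{z_j}$. For each $j$ add a source $*j$, with arrow space $V_j$ and object $\bigoplus_iZ_{z_j,i}\otimes G_i$. Give the new sources a small weight $\varepsilon$.

A representation $N$ of the old quiver extends to a representation $N^+$ of the new one, with $N^+_{*j}=\bigoplus_i\Hom(Z_{z_j,i},N_i)$ and arrows given by $N(\zeta_j)$. The functor $(-)^+$ is exact, and the new family is $R^+$.

\begin{lemma}\label{lem:points}
For small $\varepsilon$ this gives an active linear system, with families $A'\subset Z'$ and $M'=Z'/A'$, whose size is at most the old size. If the sizes agree, then $Z'=Z^+$, the restriction of $M'$ to the old quiver is $M$, and $M'_{y,*j}$ is the image of $M_y(\zeta_j)$.
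\end{lemma}
\begin{proof}
Put $\Sigma'=\Sigma\cup\{z_1,\dots,z_n\}$ and $Q'=(Q\oplus\bigoplus_jR_{z_j}/Z_{z_j})^+$. A presentation $f$ for the new quiver gives a presentation $f^\flat$ for the old one, with
\[
 F_i^\flat=F_i\oplus\bigoplus_jZ_{z_j,i}\otimes F_{*j}.
\]
They have the same cone, and $N^+(f)=N(f^\flat)$.

Suppose $\Hom(f',Q')=0$. A class supported away from $\Sigma'$ is then represented by some $\delta\colon V'\to\bigoplus W_i\otimes F_i^\flat$. Apply lemma~\ref{lem:killed} to the projections $\phi_j\colon f^\flat\to Z_{z_j}\otimes F_{*j}$. We obtain maps $\psi_j\colon F_i'^\flat\to Z_{z_j,i}\otimes F_{*j}\subseteq F_i^\flat$ with $\phi_j\delta=\phi_j\psi_jf'^\flat$. The $j$th component of $\delta-\sum\psi_jf'^\flat$ therefore lies in $V_j\otimes F_{*j}$. This is a representative for the new quiver, so we have a linear system.

If all slopes of $N$ are $<\mu$, then $\Hom(Z_{z_j},N)=0$. So every nonzero subrepresentation of $N^+$ is nonzero at the sink, and for small $\varepsilon$ all slopes of $N^+$ are $<\mu$. This applies to $Q'$ and to $(R/Z)^+$. All slopes of $Z^+$ are $\geq\mu$. Hence $(R^+)^{\geq\mu}=Z^+$, which is nonconstant because it restricts to $Z$. Increasing $\mu$ gives an active system with $Z'\subseteq Z^+$.

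If $Z'\neq Z^+$, then $\dim Z_0'<\dim Z_0$. If $Z'=Z^+$, then the slope of $M'$ is at most that of $M^+$, which is $\mu+O(\varepsilon)$. For small $\varepsilon$ the restriction of $M'$ is thus a quotient of $Z$ of slope exactly $\mu$, hence a quotient of $M$. This proves the inequality of sizes. In case of equality the restriction is $M$. Finally $M'$ has no subrepresentation supported at a source, which determines $M'_{*j}$.
\end{proof}

\subsection{A moving stable factor}
Fix an active system of minimal size. A small perturbation of the weights only refines the Harder--Narasimhan filtration, so after adjusting $\mu$ it does not increase the size. We may therefore assume that the weights are general, in the sense that subquotients of $R_y$ of equal finite slope have proportional dimension vectors.

\begin{lemma}\label{lem:M}
The family $M$ is nonconstant.
\end{lemma}
\begin{proof}
Let $z$ be generic and let $\zeta\colon V_z\to\bigoplus W_i\otimes Z_{z,i}$ present $Z_z$. A class in $\Ext^1(\gamma\tilde\zeta,\tilde\zeta)$ supported away from $\Sigma\cup\{z\}$ comes from $\Ext^1(Z_{\gamma z},Z_z)$. It vanishes by lemma~\ref{lem:killed}, applied to the identity of $Z_z$. By proposition~\ref{prop:pencil}(a), the summand $\cN_\zeta^R=\cN_\zeta^Z$ of $\cH^0(\tilde\zeta)|_U$ has no torsion along a curve through $z$. By lemma~\ref{lem:torsion} it has a nonzero section supported at $z$.

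Suppose that all $M_y$ are isomorphic. We have an exact sequence $0\to\cL^M_\bullet\to\cL^Z_\bullet\to\cL^A_\bullet\to0$. Since $M_y(\zeta)$ has constant rank, the cokernel $\cG_z$ of
\[
 V_z\otimes\cL_0^M\to\bigoplus Z_{z,i}\otimes\cL_i^Z
\]
is projective. Moreover $\cN_\zeta^Z$ is the cokernel of $V_z\otimes\cL_0^A\to\cG_z$. By lemma~\ref{lem:nonconstant}, these last maps define a nonconstant family for some $z_1,\dots,z_n$.

Enlarge the system by these points. By minimality the size is unchanged. Lemma~\ref{lem:points} then identifies this nonconstant family with the restriction of $A'$ to the sink and the new sources. But $A'$ is constant.
\end{proof}

\begin{proposition}\label{prop:moving}
The stable factors of $M$ are not all constant.
\end{proposition}
\begin{proof}
Suppose they are. Write $\hom=\dim\Hom$, and shrink $U$ so that $\hom(M_y,S)$ is independent of $y$ for each stable factor $S$. Enlarge the system by one point $z\in U$, and take $y$ general.

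A quotient $N$ of $M_y$ of slope $\mu$ extends to a quotient of $M_y'$, having the image of $N(\zeta)$ at the new source. Since $M'_y$ is semistable,
\[
 \rk N(\zeta)/\dim N_0\geq\rk M_y(\zeta)/\dim M_0.
\]
The dimension vectors of $N$ and $M_y$ are proportional, and $\ker N(\zeta)=\Hom(M_z,N)$. Therefore
\begin{equation}\label{eq:hom}
 \hom(M_z,N)\leq c\dim N_0,\qquad c=\hom(M_z,M_y)/\dim M_0.
\end{equation}
This holds for every stable factor $S$, since either $S$ is a quotient of $M_y$ or $\hom(M_z,S)=0$.

Summing \eqref{eq:hom} over a composition series of $M_y$ gives $\sum_S\hom(M_z,S)\leq\hom(M_z,M_y)$. Left exactness gives the opposite inequality. Hence $\Hom(M_z,-)$ is exact on every filtration of $M_y$ in the category of semistable representations of slope $\mu$. In this category $M_z$ and $M_y$ have isomorphic tops. So the surjection from $M_z$ onto the top of $M_y$ lifts to $M_y$. The lift is surjective, hence an isomorphism. This contradicts lemma~\ref{lem:M}.
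\end{proof}

\subsection{Determinantal curves}
Let $M^{\mathrm{c}}\subsetneq M$ be the largest subfamily of slope $\mu$ whose stable factors are constant. Each stable summand of the socle of $M/M^{\mathrm{c}}$ maps a finite \'etale cover $U'$ of $U$ to a moduli space, with image of dimension $1$ or $2$. Choose a value $d$ which occurs, and let
\[
 S=M''/M^{\mathrm{c}}
\]
be the sum of the summands with this value. It is a family on $U$, and over $U'$ it splits into stable families $S^j$. Write $\cL_i=\cL_i^S$, and define $\WW$ using a sufficiently divisible $t$.

\begin{lemma}\label{lem:model}
There are a smooth projective surface $Y\supseteq U$, a terminal order $\cA_Y$ extending $\cA|_U$, and locally projective extensions of the $\cL_i$ and their arrows, such that the determinants of the maps
\begin{equation}\label{eq:resolution}
 f\colon V\otimes\cL_0\to\bigoplus F_i\otimes\cL_i\qquad(f\in\WW)
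\end{equation}
have no common zero on $Y$.
\end{lemma}
\begin{proof}
The determinants have no common zero on $U$. By (T1) we can choose a terminal model $Y$ on which they define a morphism. It suffices to extend the $\cL_i$ so that no boundary curve is a fixed component, and then to take reflexive hulls.

Work over the local ring of such a curve, and forget the action of $\cA$. Since the moduli space is a projective GIT quotient, after a finite extension there are lattices, preserved by the arrows, with semistable reduction. Some $f\in\WW$ is invertible on them. It remains invertible on their intersections with the original generic fibres. Now replace these intersections by the $\cA_Y$-modules they generate. Then $f$ stays surjective, and hence invertible.
\end{proof}

For general $f$, let $\cN_f$ be the cokernel of \eqref{eq:resolution} on $Y$, and $C_f$ the divisor of its determinant. This divisor is nef and avoids any given finite set. It is nonzero, because the determinants are sections of an ample bundle on the moduli space and $S$ moves. For a general pair $(f,f')$ the set $C_f\cap C_{f'}$ is finite and contained in $U$. So $\Ext^i(\cN_{f'},\cN_f)$ vanishes for $i\neq1$, and for $i=1$ it is the sum of the stalks of $\sExt^1$.

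\begin{lemma}\label{lem:surjective}
For general $(f,f')$, the natural map $\WW\to\Ext^1(\cN_{f'},\cN_f)$ is surjective.
\end{lemma}
\begin{proof}
By lemma~\ref{lem:rank}, we have $\Hom(f',Q)=0$, and for all but finitely many $y\in U$ the map $A_y(f)$ is surjective and $(R/Z)_y(f)$ is injective. The same holds for $f'$. As the pair is general, none of the exceptions lies on $C_f\cap C_{f'}$. Also the supports of $\cN_f^M$ and $\cN_{f'}^M$ have no common component.

We work near a point $y\in C_f\cap C_{f'}$. There $\cC_f^A$ is quasi-isomorphic to a projective module, $\cC_f^{R/Z}$ to a projective module in degree $-1$, and $\cC_f^M$ to the module $\cN_f^M$ of projective dimension one. Hence $\cC_f^{R/A}\to\cN_f^M$ has a section, and $\cN_f^M\to\cC_f^Z$ has a retraction. Composing with $\cC_f^{R/A}\to\cC_f^R\to\cC_f^Z$ we obtain
\[
 \cN_f^M\xrightarrow{\ \iota\ }\cC_f^R\xrightarrow{\ p\ }\cN_f^M,\qquad p\iota=\mathrm{id}.
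\]
Define $\iota',p'$ for $f'$ in the same way. Any $\delta\in\WW$ preserves the filtration of $R$, so $p\tilde\delta\iota'$ is the class that $\delta$ induces on $M$.

Let $\beta_y\in\sExt^1(\cN_{f'}^M,\cN_f^M)_y$ be given for each $y\in C_f\cap C_{f'}$. Each $\beta_y$ is a class in local cohomology at $y$. So the $\iota\beta_yp'$ define a class in $\Ext^1(\tilde f',\tilde f)$ supported on $C_f\cap C_{f'}$. By definition~\ref{def:system} it equals some $\tilde\delta$, and this $\delta$ induces all the $\beta_y$.

It remains to pass from $M$ to $S$. As $f$ is invertible on $M^{\mathrm{c}}$, there is an exact sequence $0\to\cN_f^{M/M''}\to\cN_f^M\to\cN_f\to0$ on $U$. Consider
\[
 \sExt^1(\cN_{f'},\cN_f)\to\sExt^1(\cN_{f'}^M,\cN_f)\leftarrow\sExt^1(\cN_{f'}^M,\cN_f^M).
\]
The first map is injective because $\sHom(\cN_{f'}^{M/M''},\cN_f)=0$. The second is surjective because $\cN_{f'}^M$ has projective dimension one. The classes induced by $\delta$ at the two ends have the same image in the middle, and the lemma follows.
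\end{proof}

\subsection{The case of two parameters}
Suppose $d=2$. We may assume that $U$ was chosen so that any given stable representation occurs in $S_w$ for only finitely many $w\in U$.

The class of $\delta\in\WW$ factors as
\[
 \cN_{f'}\to V\otimes\cL_0[1]\to\bigoplus F_i\otimes\cL_i[1]\to\cN_f[1].
\]
So by lemma~\ref{lem:surjective} both $\Hom(V\otimes\cL_0,\cN_f)$ and $\Ext^1(\cN_{f'},\bigoplus F_i\otimes\cL_i)$ surject onto $\Ext^1(\cN_{f'},\cN_f)$. Consider the representations
\[
 H=\Ext^1(\cL_\bullet,\cN_f),\qquad H'=\Ext^2(\cN_{f'},\cL_\bullet)^\vee=\Hom(\cL_\bullet,\cN_{f'}\otimes\omega_{\cA_Y}).
\]
Since $\Ext^2(\cN_{f'},\cN_f)=0$, the long exact sequences of \eqref{eq:resolution} show that $H(f')$ and $H'(f)$ are bijective. So $H$ and $H'$ are zero or semistable of slope $\mu$.

Let $\Xi\subset U$ be a finite set meeting every component of $C_f$. As $C_f\setminus\Xi$ is affine, $H$ is a quotient of $\Hom(\cL_\bullet,\mathcal{F})$ for a submodule $\mathcal{F}\subseteq\cH^1_\Xi(\cN_f)$ of finite length. So each stable factor of $H$ occurs in $S_w$ for some $w\in\Xi$. We can choose $\Xi$ so that this fails for any given stable representation. Hence $H=0$.

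Similarly, let $\Xi$ meet every component of $C_{f'}$. By purity, $H'$ embeds in $\Hom(\cL_\bullet,\mathcal{F})$ for a quotient $\mathcal{F}$ of $\cN_{f'}\otimes\omega_{\cA_Y}$ supported on $\Xi$. Hence $H'=0$.

Exchanging $f$ and $f'$ in the second statement, we have
\[
 \Ext^1(\cL_0,\cN_f)=0,\qquad\Hom(\cL_0,\cN_f\otimes\omega_{\cA_Y})=0.
\]
Moreover $\Ext^1(\cL_0,\cN_f\otimes\omega_{\cA_Y})=\Ext^1(\cN_f,\cL_0)^\vee$ is nonzero, since \eqref{eq:resolution} does not split. Thus $\chi(\cL_0,\cN_f\otimes\omega_{\cA_Y})<0\leq\chi(\cL_0,\cN_f)$. Lemma~\ref{lem:RR} gives $(K_Y+\Delta_Y)\cdot C_f<0$, contrary to our assumption.

\subsection{The case of one parameter}
Suppose $d=1$. Over $U'$ the module $\cN_f$ is the sum of the $\cN_f^{S^j}$, and $\WW$ acts diagonally. By lemma~\ref{lem:surjective}, the supports of $\cN_f^{S^j}$ and $\cN_{f'}^{S^k}$ are disjoint for $j\neq k$. They consist of general fibres of the classifying maps of $S^j$ and $S^k$. So the product of these two maps has one-dimensional image. It follows that the classifying map of $S$ has one-dimensional image. Hence $S$ is constant along a generic member $C$ of a pencil. We construct a representation $F$ to which proposition~\ref{prop:pencil}(b) applies.

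The stable factors of $M''_y$ are the same for all $y\in C\cap U$. Let $\mathcal{W}$ be the category of semistable representations with only these factors, and with Loewy length at most the length of $M_y$. It is the module category of a finite-dimensional algebra. Let $\Pi\in\mathcal{W}$ be the projective cover of $S_y$.

For a cofinite subset $C^\circ\subseteq C\cap U$, let $\bar F$ be the quotient of $\Pi$ by the common kernel of all maps $\Pi\to M_y$ with $y\in C^\circ$. Identify the constant family $A$ with one of its members. Let $\mathcal{X}\subseteq\Ext^1(\bar F,A)$ be spanned by the pullbacks of
\[
 0\to A\to Z_y\to M_y\to0
\]
along all maps $\bar F\to M_y$, for all $y\in C^\circ$ and all identifications $A_y\cong A$. Choose $C^\circ$ so small that neither $\bar F$ nor $\mathcal{X}$ changes when it is shrunk further. Let
\[
 0\to A\otimes\mathcal{X}^\vee\to F\xrightarrow{\ p\ }\bar F\to0
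\]
be the universal extension. All slopes of $F$ are $\geq\mu$. The construction is canonical, so $\gamma F\cong F$ if $\gamma C=C$. For $y\in C^\circ$, every map $F\to M_y$ factors through $\bar F$ and lifts to $Z_y$.

For $y\in C^\circ$ we have $\Hom(\bar F,M_y)\neq0$. For general $y\in U$ this space vanishes, since no summand of the top of $\bar F$ occurs in $M_y$. So the dimension of $\Hom(F,R_y)=\Hom(F,Z_y)$ jumps along $C$. Hence $\cN_F^R$, and with it $\cH^0(\tilde F)$, has torsion along $C$.

Consider a class in $\Ext^1(\tilde F,\tilde F)$ supported at a point of $U$, and remove that point from $C^\circ$. The class comes from some $\delta\in\Ext^1(F,F)$. By lemma~\ref{lem:killed}, $\delta$ is killed by all maps $F\to Z_w$ with $w\in C^\circ$, and hence by all maps $F\to M_w$.

Choose an embedding $\bar F\hookrightarrow\bigoplus M_{w_j}$ with $w_j\in C^\circ$, and let $N$ be its cokernel. Then $p\delta$ is the boundary of some $h\in\Hom(F,N)=\Hom(\bar F,N)$. The preimage of $h(\bar F)$ in $\bigoplus M_{w_j}$ lies in $\mathcal{W}$. So $h$ lifts on $\Pi$, and the lift factors through $\bar F$ by definition. Thus $p\delta=0$.

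Next choose a basis of $\mathcal{X}$ consisting of pullbacks from points $y_j\in C^\circ$. It exhibits $F$ as a fibre product, that is, it gives an exact sequence
\[
 0\to F\to\bar F\oplus\bigoplus Z_{y_j}\to\bigoplus M_{y_j}\to0.
\]
The first map kills $\delta$, so $\delta$ is the boundary of a map $F\to\bigoplus M_{y_j}$. Every such map lifts, so $\delta=0$.

Proposition~\ref{prop:pencil}(b) now contradicts our assumption. This completes the proof of theorem~\ref{thm:kodaira}.\qed

\section{Classification of the orders}\label{sec:classification}
Let $\cA$ be a terminal order on $X$. We consider the condition
\begin{equation}\label{eq:genus}
 q(X)=0,\quad\text{and each $\tilde D_i$ has the same geometric genus as $D_i$.}
\end{equation}

\begin{lemma}\label{lem:genus}
If $\mathrm{K}_0(\cA)$ is finitely generated, then \eqref{eq:genus} holds.
\end{lemma}
\begin{proof}
The determinants of the modules $\cA\otimes\ell$, for $\ell\in\operatorname{Pic}^0X$, form a countable set. So $q(X)=0$.

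By Tsen's theorem, $\cA/\cJ_i$ is generically a matrix algebra over $\CC(\tilde D_i)$. Choose a vector bundle $\mathcal{V}$ on $\tilde D_i$ which is an $\cA$-stable lattice in its simple left module. By (T4), the functor $-\otimes^{\mathbf{L}}_\cA\mathcal{V}$ sends the simple module at a general $s\in\tilde D_i$ to a complex of class $[\cO_s]-[\cO_{\sigma s}]$, where $\sigma$ generates the Galois group. So the map $s\mapsto\cO(s-\sigma s)$ has countable image, and is constant. Thus $\sigma$ acts trivially on the Jacobian, and the genera agree.
\end{proof}

\begin{lemma}\label{lem:mmp}
Suppose that \eqref{eq:genus} holds and that $\alpha$ has Kodaira dimension $-\infty$. Then $X$ is an iterated blowup of $\PP^2$ or of some $\FF_n$, on which $\alpha$ is trivial or is the class of an anticanonical order.
\end{lemma}
\begin{proof}
Condition \eqref{eq:genus} passes to blowdowns. By (T1) and (T2) we may assume that $X=\PP^2$, or that $X=\FF_n$ with $(K_X+\Delta_X)\cdot F<0$ for a fibre $F$. If $D=0$ then $\alpha=0$, so assume $D\neq0$.

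By Riemann--Hurwitz, each cover is either an \'etale cover of a curve of genus one, or a cover of a rational curve with exactly two branch points. So each connected component $D'$ of $D$ is a smooth curve of genus one or a cycle of rational curves. On $\PP^2$ this means that $D$ is a cubic.

On $\FF_n$ we have $\mathrm{H}^0(K_X+D')\cong\mathrm{H}^0(\omega_{D'})=\CC$. So $|K_X+D'|$ consists of one divisor $E$, which is disjoint from $D'$. In particular $D'\cdot F\geq2$. Since $\Delta_X\geq\frac12D$, we also have $D\cdot F\leq3$. Hence $D$ is connected and $E\cdot F\leq1$. If $E=0$ we are done. Otherwise $E$ is the negative section, because all other curves move. From $E\cdot D=0$ we get $E^2=K_X\cdot E$, so $E^2=-1$. Contracting $E$ brings us back to $\PP^2$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:main}]
We saw in section~\ref{sub:silting} that (1) implies (2). By theorem~\ref{thm:kodaira} and lemma~\ref{lem:genus}, (2) implies the hypotheses of lemma~\ref{lem:mmp}.

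So does (3). Indeed, $K+\Delta$ has degree $-3/m$ on a noncommutative plane, and \eqref{eq:genus} holds there. Blowing up only adds ramification curves with rational covers, by the proof of proposition~\ref{prop:blowup}. So \eqref{eq:genus} holds on a model dominating $X$, and hence on $X$.

The conclusion of lemma~\ref{lem:mmp} implies (1) and (3), by section~\ref{sub:planes}, propositions~\ref{prop:blowup} and~\ref{prop:hirzebruch}, and (T3). This proves the equivalence.

The same results show that the Euler form is an iterated numerical blowup of $\mathrm{K}_0(\PP^2)$ or $\mathrm{K}_0(\FF_n)$, with multiplicities in $\{1,m\}$. Here $\mathrm{K}_0(\FF_n)$ is $\mathrm{A}$ or $\mathrm{B}(1)$, according to the parity of $n$.

Conversely, the forms with $m=1$ come from rational surfaces. For $m\geq2$, take a smooth anticanonical curve on $\PP^1\times\PP^1$ or $\PP^2$, with a connected cyclic \'etale cover of degree $m$. By \cite{AM} this is the ramification of an anticanonical order. For each $i$, blow up a point on the ramification curve if $m_i=1$, and off it if $m_i=m$. This realises the given form.
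\end{proof}

\begin{proof}[Proof of corollary~\ref{cor:main}]
A lattice of surface type has a degree $\delta$, which is invariant under isometry. It equals $K^2$ for a surface, and drops by $m^2$ under a numerical blowup of multiplicity $m$ \cite{dTV}.

For (1), the order is as in lemma~\ref{lem:mmp} and has rank~4. Its degree $9-m^2$ is not $8$. So it is the blowup of one unramified point on a noncommutative plane with ramification index $m$. By section~\ref{sub:planes} this is the construction of \cite{BP}.

For (2), an iterated numerical blowup of rank $n$ satisfies $12-n-\delta=\sum(m_i^2-1)$. For the forms of theorem~\ref{thm:main} this is a multiple of $m^2-1$. For $\mathrm{B}(2,3,1,\dots,1)$ it equals $11$, which has no divisor of that shape.
\end{proof}

\begin{remark}
Condition \eqref{eq:genus} and rationality of $X$ do not suffice. On a rational elliptic surface with a section, take an order ramified on two smooth fibres, with \'etale covers of degrees $2$ and $3$. It satisfies \eqref{eq:genus}, but $K_X+\Delta_X$ is one sixth of a fibre. By theorem~\ref{thm:kodaira}, no order with this Brauer class, on any projective model, has a full exceptional collection.
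\end{remark}

\begin{remark}
We have only treated surfaces finite over their centre. Our results do not exclude that $\mathrm{B}(2,3)$ is the Euler form of a noncommutative surface of another kind.
\end{remark}

\end{document}
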